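# Matching polytopes in minor-closed classes: perfect matchings are easy, matchings are hard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the perfect matching polytope has polynomial extension complexity in every proper minor-closed class of graphs. This extends theorems of Barahona for planar graphs and Gerards for bounded genus. In contrast, we prove that the matching polytope of a subcubic planar graph on $n$ vertices can require linear, and even semidefinite, formulations of size $2^{\Omega(\sqrt n)}$. This bound is tight.

## 1. Introduction

Let $\mathrm{PM}(G)$ and $\mathrm{MP}(G)$ be the convex hulls of the perfect matchings and of all matchings of a graph $G$. For a polytope $P$, let $\mathrm{xc}(P)$ be the least number of inequalities in a linear system that projects onto $P$. Let $\mathrm{sxc}(P)\le \mathrm{xc}(P)$ be the least $r$ such that $P$ is a projection of an affine slice of the cone of $r\times r$ positive semidefinite (PSD) matrices.

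**Previous results.** Rothvoss [19] proved $\mathrm{xc}(\mathrm{PM}(K_n))=2^{\Omega(n)}$, and a recent preprint of OpenAI [17] proves the same bound for sxc. Barahona [3] gave a polynomial-size formulation of $\mathrm{PM}(G)$ for planar graphs. Gerards [9] extended it in 1991 to graphs on any fixed surface. Both formulations also cover $T$-joins.

These results leave two questions open.

1. Is excluding a fixed minor enough for $\mathrm{PM}(G)$ to have a polynomial-size formulation?
2. Does $\mathrm{MP}(G)$ have one when $G$ is planar? The usual reduction to perfect matchings destroys planarity, and matching has no planarizing gadget [13].

To our knowledge, the best upper bound for both questions was the $2^{O(\sqrt n)}$ that follows from separators, and no superpolynomial lower bound was known. We answer both.

**Theorem 1.** For every graph $H$ there is a constant $c_H$ such that $\mathrm{xc}(\mathrm{PM}(G))\le n^{c_H}$ for every $H$-minor-free graph $G$ on $n\ge2$ vertices.

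**Theorem 2.** There is $c>0$ such that, for every large $n$, some $n$-vertex planar graph $G$ of maximum degree 3 satisfies $\mathrm{sxc}(\mathrm{MP}(G))\ge 2^{c\sqrt n}$.

**Corollary 3.** Let $\mathcal G$ be a minor-closed class.

* (a) The perfect matching polytopes of $\mathcal G$ have polynomial extension complexity if and only if $\mathcal G$ is proper.
* (b) If $\mathcal G$ excludes a planar graph, its matching polytopes have extension complexity $O(n)$. If $\mathcal G$ is proper and contains all planar graphs, their worst-case xc and sxc are both $2^{\Theta(\sqrt n)}$.

Moreover, $T$-join polytopes of $K_6$-minor-free graphs can have $\mathrm{sxc}=2^{\Omega(\sqrt n)}$.

**Method and credit.** We start from the idea that Aprile, Fiorini, Huynh, Joret and Wood [1] used for spanning trees. In the game of computing a slack, Alice's vertex set may be assumed connected, and a separator tree then lets her communicate with few bits.

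For perfect matchings, both sides of Alice's cut may be assumed connected. We show that this gives the dual of her cut a separator tree with separators of *constant* size, even in the presence of vortices. Every parity she needs from Bob then has an $O(\log n)$-bit name.

For general matchings, unmatched vertices act as edges to one extra vertex, so connectivity of the second side says nothing. We exploit this to encode a Tseitin formula in the plane. Tseitin formulas were used for extension complexity in [10]. Our final step follows the sum-of-squares approach of [12, 15, 17]. In particular, Lemma 11 is a variant of the coordinate-by-coordinate Gram matrix argument of [17].

## 2. Parities on a separator tree

By Edmonds [6], apart from nonnegativity and degree constraints, $\mathrm{PM}(G)$ is described by $x(\delta(U))\ge1$ and $\mathrm{MP}(G)$ by $2x(E(U))\le |U|-1$, for odd sets $U$. By Yannakakis [20], $\mathrm{xc}(P)\le s$ if every slack in a description of $P$ is a nonnegative combination of $s$ fixed nonnegative functions on the vertices of $P$.

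A *hierarchy* on a finite set $J$ is a rooted binary tree with leaf set $J$. The set of leaves below a node is a *cluster*. For bits $(p_i)_{i\in J}$, let $p_Z\in\{0,1\}$ be the parity of $\sum_{i\in Z}p_i$. Disjoint sets satisfy $p_Z+p_{Z'}-p_{Z\cup Z'}=2p_Zp_{Z'}$. Hence every hierarchy gives

$$\mathrm{exc}(p):=\sum_{i\in J}p_i-p_J=\sum_{\text{sibling clusters }\{Z,Z'\}}2p_Zp_{Z'}.\tag{1}$$

The following bound is standard (compare [14]). We include the proof because it illustrates (1).

**Proposition 4.** If $G$ has treewidth $w$, then $\mathrm{xc}(\mathrm{MP}(G))\le 2^{O(w)}n$.

*Proof.* Add a half-edge at each vertex, used exactly when that vertex is unmatched. Let $p_e=1$ if $e$ is used and has exactly one end in $U$. The slack of the odd set $U$ is $\mathrm{exc}(p)$.

A binary tree-decomposition gives a hierarchy on the $O((w+1)n)$ edges and half-edges in which each cluster $Z$ shares at most $w+1$ vertices with its complement. The bit $p_Z$ is the parity of the number of vertices of $U$ covered by used members of $Z$. Unshared vertices of $Z$ are always covered in this way. So, as $U$ varies, $p_Z$ ranges over at most $2^{w+2}$ functions of the matching. Apply (1). ∎

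**Lemma 5.** A graph of treewidth $w$ and maximum degree at most 3 has a hierarchy on its vertices in which at most $9(w+1)$ edges leave each cluster.

*Proof.* Take a rooted binary tree-decomposition of width $w$, and assign each vertex to its highest bag. Let $Z_b$ be the set of vertices assigned at or below the bag $b$. Every edge leaving $Z_b$ has its outer end in $b$, so there are at most $3(w+1)$ such edges. Assemble $Z_b$, in any order, from at most two such sets and at most $w+1$ single vertices. ∎

## 3. Surfaces with vortices

Fix $\alpha\ge3$. Take a closed surface $\Sigma$ of Euler genus at most $\alpha$, and remove the interiors of at most $\alpha$ disjoint closed discs, called *holes*. Let $\Delta$ be a triangulation of what remains by a simple graph.

An *$\alpha$-atlas* on $\Delta$ is a set $C$ of *places* $c$, each with a vertex set $B_c$ of size at most $\alpha$, as follows.

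* Each triangle is a place, and its vertex set consists of its corners.
* A hole with boundary cycle $w_1\dots w_m$ has *ring places* $c_1,\dots,c_m$, where $w_j,w_{j+1}\in B_{c_j}$ and indices are cyclic. Each vertex in these places is either some $w_i$ or is *private*, meaning that it lies in no place outside this ring. The places of the ring containing a given vertex form a cyclic interval.

Put $B=\bigcup_c B_c$. Define a cubic graph $\Lambda$ on $C$ with labelled edges:

* For each edge $uv$ of $\Delta$, join the places on its two sides by an edge labelled $\{u,v\}$. The place on the hole side of $w_jw_{j+1}$ is $c_j$.
* Join $c_j$ to $c_{j+1}$ by a *ring edge* labelled $B_{c_j}\cap B_{c_{j+1}}$.

The graph $\Lambda$ embeds in $\Sigma$, with one face around each vertex of $\Delta$ and one central face in each hole.

Let $\mathcal Z$ be the $\mathbb F_2$-space of families $D=(D_c)_{c\in C}$ in which each $D_c\subseteq B_c$ has even size and each vertex lies in an even number of the $D_c$. For $U\subseteq B$ and $Z\subseteq C$, define a linear form on $\mathcal Z$ by

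$$\lambda_{U,Z}(D)=\sum_{c\in Z}|D_c\cap U| \bmod 2 .$$

**Lemma 6.** There is a set $\mathcal F$ of $|C|^{O_\alpha(1)}$ linear forms such that every $U\subseteq B$ admits a hierarchy on $C$ with $\lambda_{U,Z}\in\mathcal F$ for all clusters $Z$.

*Proof.* Let $u\ne v$ belong to the label of an edge $cc'$ of $\Lambda$. The family with $D_c=D_{c'}=\{u,v\}$ and all other sets empty is an *elementary vector* of that edge.

**Step 1: the elementary vectors span a subspace of codimension at most $2\alpha$.**

We reduce a given $D\in\mathcal Z$ by adding elementary vectors. For each vertex $u$ of a ring, choose a path in the ring through exactly the places containing $u$. Choose a *home* on this path, taking $c_i$ if $u=w_i$.

Work from the ends of the path towards the home. Whenever $u\in D_{c_j}\setminus\{w_j,w_{j+1}\}$ and $c_j$ is not the home, move $u$ to the next place. To do so, add the elementary vector for $\{u,w\}$, where $w$ is the common end of the boundary edges of the two places. Apart from moving $u$, this changes only the membership of $w$, in two places whose boundary edges contain $w$.

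Afterwards a private vertex can occur only at its home, so by parity it occurs nowhere. Thus $D_{c_j}$ is empty or equals $\{w_j,w_{j+1}\}$. In the second case, move this pair to the adjacent triangle.

Now $D$ is an element of the cycle space of the vertex–triangle incidence graph of $\Delta$. This graph is cellularly embedded in $\Sigma$. It has one face for each hole, and one quadrilateral face for each interior edge of $\Delta$. The quadrilaterals are elementary vectors. By Euler's formula, the face boundaries span a subspace of codimension at most $\alpha$ in the cycle space. Since there are at most $\alpha$ holes, Step 1 follows.

**Step 2: both sides are connected.**

Call two vertices of $B$ adjacent if they share a place. This makes $B$ connected. Suppose that $U$ and $B\setminus U$ are both nonempty and connected. Let $\Lambda_U$ be the spanning subgraph of $\Lambda$ consisting of all ring edges and the duals of the edges of $\Delta$ with exactly one end in $U$. We claim that $\Lambda_U$ has treewidth $O_\alpha(1)$.

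A noncentral face of $\Lambda_U$ contains a vertex of $\Delta$, and hence its whole component in $\Delta-\delta(U)$. If that component contains a boundary vertex, the face is incident with a ring place. Otherwise its vertices lie only in triangles, so by connectivity it is all of $U$ or all of $B\setminus U$. Thus at most two faces are incident with no ring place.

Put a new vertex in each face of $\Lambda_U$ and join it to all places incident with that face. The resulting graph embeds in $\Sigma$. Each of its vertices is within distance 4 of one of at most $\alpha+2$ vertices, namely those in the central faces and in the exceptional faces. So each component has diameter $O(\alpha)$. Graphs of bounded genus and bounded diameter have bounded treewidth [7], which proves the claim.

By Lemma 5, there is a hierarchy in which at most $\kappa=\kappa(\alpha)$ edges of $\Lambda_U$ leave each cluster.

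Define $\mathcal F$ to be the set of forms that vanish on the elementary vectors of all but at most $\kappa$ edges of $\Lambda$. This set does not depend on $U$. By Step 1,

$$|\mathcal F|\le(|E(\Lambda)|+1)^\kappa\,2^{\kappa\alpha^2+2\alpha}.$$

If $\lambda_{U,Z}$ is nonzero on the elementary vector for $cc'$ and $\{u,v\}$, then $Z$ separates $c$ from $c'$ and $U$ separates $u$ from $v$. So $cc'$ is an edge of $\Lambda_U$ leaving $Z$. Therefore $\lambda_{U,Z}\in\mathcal F$ for every cluster.

**Step 3: general $U$.**

Say that $U$ *splits* $c$ if $B_c$ meets both $U$ and $B\setminus U$. Unsplit places contribute zero to every $\lambda_{U,Z}$, and $\lambda_{U,C}=0\in\mathcal F$. So unsplit places can be deleted from a hierarchy or attached at its top. It suffices to construct a hierarchy on the split places, which we do by induction on their number.

If there are none, or if Step 2 applies, we are done. Complementing $U$ changes no form. We may therefore assume that $U=U_1\sqcup U_2$, where both parts are nonempty and no place meets both.

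The places split by $U$ are then partitioned into those split by $U_1$ and those split by $U_2$. Both classes are nonempty because $B$ is connected. On class $i$ we have $U\cap B_c=U_i\cap B_c$. Join the two hierarchies given by induction under a new root, whose form is zero. ∎

## 4. Proof of Theorem 1

We may assume that $H$ is nonplanar and that $G$ has a perfect matching. Constants in this section depend on $H$. We use the Robertson–Seymour structure theorem in the following form.

**Structure theorem** (Diestel, Kawarabayashi, Müller and Wollan [5, Theorem 4]). There is a constant $a$ such that every $H$-minor-free graph has a rooted tree-decomposition $(V_t)$, with sets $A_t\subseteq V_t$ of size at most $a$, satisfying the following.

1. The torso at $t$, minus $A_t$, is the union of a graph $G_t$ embedded in a surface of Euler genus at most $a$ and at most $a$ disjoint *vortices*.
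2. Each vortex meets $G_t$ in vertices $w_1,\dots,w_m$, which lie in this order on the boundary of a disc otherwise disjoint from $G_t$. These discs have disjoint interiors. The vortex has a path-decomposition $Y_1,\dots,Y_m$ with $w_j\in Y_j$ and $|Y_j|\le a$.
3. If $t'$ is a child of $t$, then $V_t\cap V_{t'}\subseteq A_{t'}$. Moreover, $(V_t\cap V_{t'})\setminus A_t$ is contained in some $Y_j$, or in a vertex, an edge or a face-bounding triangle of $G_t$.

**An atlas for each node.** Only $O(1)$ faces bounded by a triangle contain a vortex disc or fail to be discs. Add their corners to $A_t$, but keep these vertices in the drawing.

Shrink the vortex discs slightly to make them disjoint, and add their boundaries to the drawing, subdivided as needed. Extend the drawing to a triangulation of their complement with $O(n)$ vertices, leaving the other triangular faces intact.

Give each new boundary vertex a bag consisting of itself and the preceding original bag $Y_j$. Then add to every bag the next boundary vertex. The result is an $O(1)$-atlas. Each set $(V_t\cap V_{t'})\setminus A_t$, for a child $t'$, lies in a place. So does $e\setminus A_t$ for each edge $e$ of $G[V_t]$.

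**Splitting the slack.** Assign each edge of $G$ to one bag containing its ends. Let $E_t$ be the set of edges assigned at or below $t$. Partition $E_t$ into *cells*: the single edges assigned to $t$, and the nonempty sets $E_{t'}$ for children $t'$. Assign each cell $F$ a place $c(F)$ as in the previous paragraph.

For an odd set $U$ and a perfect matching $M$, put $p_F(M)=|M\cap\delta(U)\cap F|\bmod2$. Telescoping gives

$$|M\cap\delta(U)|-1=\sum_t \mathrm{exc}\big((p_F(M))_{F\text{ a cell of }t}\big).\tag{2}$$

Only nodes with at least two cells contribute, and there are at most $|E(G)|$ of them. Fix one such node $t$.

**Removing the apices.** The *type* of $M$ records, for each vertex of $A_t$, which cell contains its matching edge, if any does. There are $n^{O(1)}$ types. Fix a type and a representative $M_0$. For $M$ of that type, put

$$D_F(M)=V(M\cap F)\,\triangle\,V(M_0\cap F).$$

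This set has even size and avoids $A_t$. A vertex incident with $E_{t'}$ and outside $V_t$ has all its edges in $E_{t'}$, so both matchings cover it within that cell. Hence $D_F(M)\subseteq B_{c(F)}$.

Similarly, a vertex incident with $E_t$ and outside $A_t$ has all its edges in $E_t$. So the symmetric difference of all the $D_F(M)$ is empty. Taking symmetric differences within each place therefore gives a vector $D(M)\in\mathcal Z$, independent of $U$. Also,

$$p_F(M)\equiv p_F(M_0)+|D_F(M)\cap U|\pmod2 .$$

Build a hierarchy on the cells in two stages. First merge the cells of each place $c$ in a fixed order. Then follow Lemma 6 for $U\cap B$, ignoring places without cells.

Consider $p_Z$ as a function on the matchings of our type. For a first-stage cluster, it is determined by $Z$, the set $U\cap B_c$, and one bit. For a second-stage cluster, it equals a constant plus $\lambda(D(M))$ modulo 2, for some $\lambda\in\mathcal F$. So every $p_Z$ belongs to a family of $n^{O(1)}$ Boolean functions that does not depend on $U$.

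By (1) and (2), every odd-cut slack is a nonnegative combination of functions

$$\mathbf 1[M\text{ has a given type at }t]\cdot p(M)\,p'(M),$$

where $p,p'$ belong to the corresponding family. There are $n^{O(1)}$ such functions. Adding the $|E(G)|$ slacks of the constraints $x_e\ge0$ proves Theorem 1. ∎

## 5. A calculus of planar gadgets

A *promise* is a bipartite graph between finite sets $X$ and $Y$. We write $x\sim y$ for adjacency and $N(\cdot)$ for neighbourhoods. We identify sets with their indicator functions.

A *network* is a plane multigraph in which each vertex $v$ has a *colour* $c_v\subseteq X$ and a bit $\tau_v$, and each edge $e$ has an *occupancy* $o_e\subseteq Y$. We require

$$c_u(x)=c_v(x)\quad\text{whenever } e=uv,\ y\in o_e,\ x\sim y.\tag{3}$$

For $x\sim y$, a vertex $v$ is a *defect* if $x\in c_v$ and $\tau_v+\sum_{e\ni v}o_e(y)$ is odd. Let $\mathrm{def}(x,y)$ be the number of defects.

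**Lemma 7.** Consider a network with $m$ vertices and edges. Suppose that every $x$ has a neighbour and that $\mathrm{def}(x,y)$ is odd whenever $x\sim y$. Then there are a subcubic planar graph $G$ on $O(m)$ vertices, odd sets $U_x$, and matchings $M_y$ such that

$$|U_x|-1-2|M_y\cap E(U_x)|=\mathrm{def}(x,y)-1\qquad(x\sim y).$$

*Proof.* Replace a vertex $v$ of degree $k$ by a block consisting of a path $q_1r_1\dots q_kr_k$ and vertices $p_i$ adjacent to $q_i$ and $r_i$. If necessary, extend the path by one vertex so that the order of the block has parity $\tau_v$. Attach the original edges to the $p_i$ in their cyclic order. The resulting graph is planar and subcubic.

Let $M_y$ contain the original edges occupied at $y$. A block still has a Hamiltonian path after any of its $p_i$ are deleted. So we can extend $M_y$ inside the blocks to miss at most one vertex in each.

Let $U_x$ be the union of the blocks with $x\in c_v$. If $x\sim y$, then by (3) no edge of $M_y$ leaves $U_x$, and the unmatched vertices of $U_x$ correspond to the defects. This gives the formula and shows that $|U_x|$ is odd. ∎

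A *wire* is a pair $[c,o]$ with $c\subseteq X$ and $o\subseteq Y$. For words $W,W'$ of wires, write $W\equiv W'$ if there is a network in a rectangle with the following properties:

* Its vertices on the left and right sides, called *ports*, have degree one. Their colours and the occupancies of their edges, read downwards, spell $W$ and $W'$ respectively.
* No other vertex is a defect for any $x\sim y$.

Such gadgets can be reflected and stacked. They can also be glued side by side, with identified ports becoming vertices of degree two with $\tau=0$. Thus $\equiv$ is an equivalence relation compatible with concatenation. Writing $1$ for the empty word, we have:

* **(R1)** $[c,o][c,o']\equiv[c,o\triangle o']$. Use one vertex of colour $c$ and degree three, with $\tau=0$.
* **(R2)** $[c,Y]\equiv1$. Use a leaf of colour $c$ with $\tau=1$.
* **(R3)** $[c,o]\equiv[c',o]$ if $c$ and $c'$ agree on $N(o)$. Use a single edge.
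* **(R4)** $[c,o]\equiv1$ if $o\cap N(c)=\emptyset$. Use a leaf of colour $c$ with $\tau=0$.

Consequently, every wire squares to 1, and wires of the same colour commute. We may also *toggle* a wire: $[c,o]\equiv[c,Y\setminus o]$.

**Lemma 8.** Let $D=\{x\in N(y):c(x)\ne c'(x)\}$. If $o$ is constant on $N(D)\cap N(c)$, then $[c,o]$ commutes with $[c',\{y\}]$.

*Proof.* Toggle if necessary, so that $o$ vanishes on $N(D)\cap N(c)$. By (R1) and (R4), replace $o$ by $o\cap N(c)$. Now $D\cap N(o)=\emptyset$, so (R3) lets us give both wires the colour $c\triangle D$. ∎

Two wires commute exactly when their crossing can be replaced by a planar gadget. From now on, let $I=\{1,2\}\subseteq\mathbb Z_5$.

**Lemma 9 (crossings).** Let $X=Y=\mathbb Z_5^2$, with $x\sim y$ if $x_i\in\{y_i,y_i+1\}$ for $i=1,2$. Then the wires

$$u=[I\times\mathbb Z_5,\ I\times\mathbb Z_5]\quad\text{and}\quad v=[\mathbb Z_5\times I,\ \mathbb Z_5\times I]$$

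commute.

*Proof.* In one coordinate, the colour $I$ has neighbourhood $\{0,1,2\}$, and the occupancy $I$ has neighbourhood $\{1,2,3\}$.

By (R1), $u$ is the product of $w=[I\times\mathbb Z_5,\ I\times\{0,1\}]$ and wires $[I\times\mathbb Z_5,\{y\}]$ with $y_2\in\{2,3,4\}$. For these three values of $y_2$, the second coordinates of $N(N(y))$ that lie in $\{0,1,2\}$ form the sets $\{1,2\}$, $\{2\}$ and $\{0\}$. Membership in $I$ is constant on each. By Lemma 8, these wires commute with $v$.

It remains to show that $w$ commutes with $v$. Put $c'=(\mathbb Z_5\times I)\cup(I\times\{0\})$. By (R3), toggling and (R1),

$$v\equiv[c',\mathbb Z_5\times I]\equiv\prod_{y:\ y_2\in\{3,4,0\}}[c',\{y\}].$$

Apply Lemma 8 to $w$ and each factor. Here $N(c)=\{0,1,2\}\times\mathbb Z_5$.

* If $y_2\in\{3,4\}$, then $D\subseteq\mathbb Z_5\times\{3,4\}$. So $N(D)\subseteq\mathbb Z_5\times\{2,3,4\}$, where the occupancy of $w$ vanishes.
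* If $y_2=0$, then $D$ lies in $\{3,4\}\times\{1\}$ or in $\{4,0\}\times\{1\}$. So $N(D)\cap N(c)$ lies in $\{2\}\times\{0,1\}$ or in $\{0\}\times\{0,1\}$. The occupancy of $w$ is constant on each of these sets.

Thus $w$ commutes with every factor. ∎

**Lemma 10 (parity tests).** Suppose the promise has no 4-cycle. For any wires $[c_i,o_i]$ and any $a:X\to\mathbb F_2$, there is a network in a disc with these ports, in the given order, such that for all $x\sim y$ the number of non-port defects equals

$$\Big(a(x)+\sum_ic_i(x)o_i(y)\Big)\bmod 2 .$$

*Proof.* For $x\sim y$ put $e_{xy}=[\{x\},\{y\}]$. By (R1), (R2) and (R4),

$$\prod_{y\in N(x)}e_{xy}\equiv1.\tag{4}$$

All these wires commute. This is clear when their colours agree. Distinct $x,x'$ have at most one common neighbour. Hence $e_{xy}\equiv[\{x\},o]$ for some $o$ disjoint from $N(x')$: take either $\{y\}$ or $N(x)\setminus\{y\}$. By (R3), this wire can be given the colour $\{x,x'\}$. The same holds for $e_{x'y'}$, so the two commute.

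Now consider a wire $[c,\{y\}]$, and let $S=c\cap N(y)$. Every $y'\ne y$ has at most one neighbour in $S$. Therefore

$$[c,\{y\}]\equiv[S,\{y\}]\equiv\prod_{y'\ne y}[S,\{y'\}]\equiv\prod_{x\in S}\ \prod_{y'\in N(x)\setminus\{y\}}e_{xy'}\equiv\prod_{x\in S}e_{xy}.$$

Using (R1) and (4), and reducing exponents modulo 2, we obtain

$$\prod_i[c_i,o_i]\equiv\prod_{x\sim y}e_{xy}^{\,a(x)+\sum_ic_i(x)o_i(y)}.$$

Take a gadget for this equivalence, and regard its right ports as ordinary vertices with $\tau=0$. The vertex for $e_{xy}$ is a defect exactly on the input $(x,y)$. ∎

## 6. The hard planar graphs

There is $\gamma>0$ such that, for every large even $d$, some cubic graph $\Xi$ on $d$ vertices satisfies $|\delta(W)|\ge\gamma|W|$ whenever $|W|\le d/2$ [4]. Let $k=3d/2$ be its number of edges. Fix bits $\ell_v$ with odd sum. For $z\in\mathbb F_2^{E(\Xi)}$, put

$$f(z)=\#\Big\{v:\ \ell_v+\sum_{e\ni v}z_e=1\Big\}-1.$$

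The number of vertices counted here is always odd.

Let $m$ be a constant, chosen in Section 7. Put $R=8\cdot5^{3m}$ and $K=2R^3$, and choose a prime $P$ with $RK\le P\le2RK$. Define inputs as follows.

* An input $x$ consists of $(x_e,a_e)\in\mathbb Z_5^m\times\mathbb F_2$ for each edge $e$, and $(s_v,\alpha_v)\in\{0,\dots,K-1\}\times\mathbb F_P$ for each vertex $v$.
* An input $y$ consists of $y_e\in\mathbb Z_5^m$ for each edge $e$, and $(t_v,\beta_v)\in\{0,\dots,K-1\}\times\mathbb F_P$ for each vertex $v$.

Encode $(x_e,a_e)_{e\ni v}$ and $(y_e)_{e\ni v}$ injectively by integers $\xi_v,\eta_v\in\{0,\dots,R-1\}$. Declare $x\sim y$ if, for all $e,j,v$,

$$x_{e,j}\in\{y_{e,j},\,y_{e,j}+1\},\tag{5}$$

$$\alpha_v+\beta_v=(K\xi_v+s_v)(K\eta_v+t_v)\quad\text{in }\mathbb F_P.\tag{6}$$

Every $x$ has a neighbour. A pair $x\sim y$ determines bits

$$z_e=a_e+\sum_{j=1}^m\mathbf1[x_{e,j}\in I]\,\mathbf1[y_{e,j}\in I]\pmod2.\tag{7}$$

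Equation (6) defines a promise without 4-cycles between the triples $(\xi_v,s_v,\alpha_v)$ and $(\eta_v,t_v,\beta_v)$. Indeed, two distinct triples of the first kind with a common neighbour have different values of $K\xi_v+s_v$. Subtracting their equations determines $K\eta_v+t_v$, and hence the neighbour.

Replace each edge $e$ of $\Xi$ by $m$ wires, where the $j$th has colour $\{x:x_{e,j}\in I\}$ and occupancy $\{y:y_{e,j}\in I\}$. Draw the wires as simple curves in general position, with $O(d^2)$ crossings. Replace each crossing by the gadget of Lemma 9. Replace each vertex $v$ by the gadget of Lemma 10 for the promise (6), with $a=\ell_v+\sum_{e\ni v}a_e$.

Each gadget reads only its own coordinates of $x$ and $y$, and $x\sim y$ implies its promise. Its size does not depend on $d$. We obtain a network of size $O(d^2)$ with $\mathrm{def}(x,y)=f(z)+1$.

Lemma 7 now gives a subcubic planar graph $G$ on $n=O(d^2)$ vertices. It also gives a matrix $S$ of slacks of valid inequalities for $\mathrm{MP}(G)$, with entries in $[0,n]$, such that

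$$S(x,y)=f(z)\qquad\text{whenever }x\sim y.\tag{8}$$

## 7. Proof of Theorem 2

By the factorization theorem [11], $S(x,y)=\operatorname{tr}(A(x)B(y))$ for PSD matrices of some order $r\le\mathrm{sxc}(\mathrm{MP}(G))+1$. By [8, Corollary 6.8], they can be chosen so that $\max\|A\|_{op}\cdot\max\|B\|_{op}\le rn$.

Give all finite sets the uniform probability measure. For a matrix-valued function, write $\|A\|=(\mathbb E\|A\|_F^2)^{1/2}$, where $\|\cdot\|_F$ is the Frobenius norm. Then

$$\|A\|\,\|B\|\le r^2n.\tag{9}$$

Operators on scalar functions act entrywise on matrix-valued functions, with the same $L^2$ operator norm. For a matrix $A'$ on a tensor product and a vector $\phi$ in its last factor or factors, write $A'[\phi]=(\mathrm{Id}\otimes\phi)^{T}A'(\mathrm{Id}\otimes\phi)$.

**Lemma 11.** Let $\Omega,\mathcal P,\mathcal Q,\Theta$ be finite sets and $L\ge1$. Let $T_*$ and $T_{\omega,\theta}$, for $\omega\in\Omega$ and $\theta\in\Theta$, be operators $L^2(\mathcal P)\to L^2(\mathcal Q)$ with nonnegative entries such that

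$$\|T_*\|\le1,\qquad\|T_{\omega,\theta}-T_*\|\le\frac1{|\Theta|L^2}.$$

Put $\phi_\theta=e_*+e_\theta/L\in\mathbb R^{\Theta\cup\{*\}}$. For every PSD-valued $A$ on $\Omega\times\mathcal P$ there is a PSD-valued $A'$ on $\Omega\times\mathcal Q$ such that

$$\|A'\|\le2\|A\|,\qquad A'(\omega,\cdot)[\phi_\theta]=T_{\omega,\theta}A(\omega,\cdot)\quad\text{for all }\omega,\theta.$$

*Proof.* At a point of $\Omega\times\mathcal Q$, let $A_*$ and $A_\theta$ be the values of $T_*A$ and $T_{\omega,\theta}A$. Both are PSD. Put $D_\theta=\sqrt{A_\theta}-\sqrt{A_*}$. If $u$ is a unit eigenvector of $D_\theta$ with eigenvalue $\mu$, then

$$|u^T(A_\theta-A_*)u|=|\mu|\;u^T\big(\sqrt{A_\theta}+\sqrt{A_*}\big)u\ge\mu^2.$$

Summing squares over an orthonormal eigenbasis gives $\|D_\theta^2\|_F\le\|A_\theta-A_*\|_F$. (This is the Powers–Størmer argument [16].)

Let $F$ be the block row with blocks $\sqrt{A_*}$ and $LD_\theta$ for $\theta\in\Theta$, and put $A'=F^TF$. Then $F(\mathrm{Id}\otimes\phi_\theta)=\sqrt{A_\theta}$, so $A'[\phi_\theta]=A_\theta$. Moreover,

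$$\|A'\|_F=\|FF^T\|_F\le\|A_*\|_F+L^2\sum_\theta\|A_\theta-A_*\|_F.$$

Take $L^2$ norms. ∎

Given $y$ and $z$, sample $x$ as follows. Choose each $x_e$ uniformly subject to (5), and determine $a_e$ from (7). Then choose each $s_v$ uniformly, and determine $\alpha_v$ from (6). By (8),

$$f(z)=\mathbb E_y\operatorname{tr}\big(B(y)\,\mathbb E[A(x)\mid y,z]\big).\tag{10}$$

We evaluate the inner expectation by applying Lemma 11 once at each vertex and then once at each edge. In each application, $\omega$ consists of all other arguments of the current matrix function.

**Vertex steps.** Take $\theta=\eta_v\in\{0,\dots,R-1\}$ and $L=1$. The value $\xi_v$ is determined by $\omega$. The operator is

$$(Tg)(t,\beta)=\mathbb E_s\,g\big(s,\,(K\xi_v+s)(K\theta+t)-\beta\big).$$

Let $T_*g$ be the constant $\mathbb Eg$. Decompose $g$ according to the additive characters of its second argument. Different characters have orthogonal images. On the trivial character, $T=T_*$. On any other, $T_*=0$, and $T$ acts as $1/K$ times a submatrix of the $P\times P$ Fourier matrix, whose norm is $\sqrt P$. Hence

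$$\|T-T_*\|\le\sqrt P/K\le\sqrt{2R/K}=1/R.$$

**Edge steps.** Take $\theta=z_e\in\{0,1\}$ and $L=144^{12/\gamma}$. The operator $T_\theta$ averages over $(x_e,a_e)$ given $y_e$ and $z_e=\theta$. The operator $T_*=(T_0+T_1)/2$ is a Markov operator preserving uniform measure, so $\|T_*\|\le1$. Also,

$$(T_\theta-T_*)g=\pm J^{\otimes m}\,\frac{g(\cdot,0)-g(\cdot,1)}2,$$

where $J$ acts on functions on $\mathbb Z_5$ by

$$(Jh)(i)=\frac12\sum_{j\in\{i,i+1\}}(-1)^{\mathbf 1[i,j\in I]}h(j).$$

We have $\|Jh\|\le\|h\|$, with equality only if the two summands agree for every $i$. This means $h(0)=h(1)=h(2)=-h(3)$ and $h(3)=h(4)=h(0)$, which forces $h=0$. So $\|J\|<1$. Choose $m$ with $\|J\|^m\le1/(2L^2)$. This choice depends only on $\gamma$.

**The resulting representation.** Compression by a fixed vector commutes with averaging. So the $d+k$ applications produce a PSD-valued function $A^\sharp(y)$, independent of $z$, with $\|A^\sharp\|\le2^{d+k}\|A\|$ and

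$$\mathbb E[A(x)\mid y,z]=A^\sharp(y)[\psi(y)\otimes\phi(z)],$$

where

$$\psi(y)=\bigotimes_v(e_*+e_{\eta_v}),\qquad\phi(z)=\bigotimes_e(e_*+e_{z_e}/L).$$

Let $Q$ be the PSD matrix of the quadratic form $u\mapsto\mathbb E_y\operatorname{tr}\big(B(y)A^\sharp(y)[\psi(y)\otimes u]\big)$. Since $\|\psi(y)\|^2=2^d$, inequality (9) bounds its diagonal entries by $2^{2d+k}r^2n\le8^kr^2n$. As $Q$ is PSD, this also bounds the absolute values of all its entries.

The coordinates of $\phi(z)$ are indexed by partial assignments $\sigma\in\{0,1,*\}^{E(\Xi)}$. They equal $L^{-|\sigma|}\mathbf1_\sigma(z)$, where $|\sigma|$ counts the assigned bits and $\mathbf 1_\sigma$ indicates agreement with $\sigma$. Thus (10) becomes

$$f=\sum_{\sigma,\sigma'}Q_{\sigma\sigma'}\,L^{-|\sigma|-|\sigma'|}\,\mathbf1_\sigma\mathbf1_{\sigma'}.\tag{11}$$

**Grigoriev's functional [12].** For $F\subseteq E(\Xi)$, let $\chi_F(z)=(-1)^{\sum_{e\in F}z_e}$. Write $\ell(W)=\sum_{v\in W}\ell_v$. Define a linear functional by $\tilde{\mathbb E}\chi_F=(-1)^{\ell(W)}$ if $F=\delta(W)$ with $|W|\le d/4$, and $\tilde{\mathbb E}\chi_F=0$ otherwise. Such a $W$ is unique because $\Xi$ is connected. This functional has three properties.

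1. $\tilde{\mathbb E}f=-1$. Indeed, each violation indicator $(1-(-1)^{\ell_v}\chi_{\delta(v)})/2$ is sent to zero.

2. $|\tilde{\mathbb E}(\mathbf1_\sigma\mathbf1_{\sigma'})|\le1$. Indeed, the product is zero or the indicator of a subcube, whose Fourier coefficients have absolute sum 1.

3. $\tilde{\mathbb E}g^2\ge0$ whenever $\deg g\le D:=\gamma d/8=\gamma k/12$. To see this, call edge sets of size at most $D$ equivalent if their symmetric difference is a cut. By expansion, the smaller side of such a cut has size at most $2D/\gamma=d/4$. In each class fix $F_0$, and write $F\triangle F_0=\delta(W_F)$ with $|W_F|\le d/4$. Then $W_F\triangle W_{F'}$ has size at most $d/2$, so it is the smaller side of the cut $F\triangle F'$. Hence $\tilde{\mathbb E}(\chi_F\chi_{F'})=(-1)^{\ell(W_F)}(-1)^{\ell(W_{F'})}$ within a class, and this value is zero between classes. The matrix of these values is PSD.

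Apply $\tilde{\mathbb E}$ to (11). The terms with $|\sigma|,|\sigma'|\le D$ come from a principal submatrix of $Q$. They form a sum of squares of polynomials of degree at most $D$, so their total contribution is nonnegative. There are at most $9^k$ other terms, each contributing at most $8^kr^2nL^{-D}$ in absolute value. Since $L^D=144^k$, we get

$$1\le 72^k\,r^2n\,144^{-k}.$$

Thus $r^2n\ge2^k$. As $n=O(k^2)$, this gives $r=2^{\Omega(\sqrt n)}$. Adding isolated vertices covers all large $n$. ∎

## 8. Proof of Corollary 3

Part (a) follows from Theorem 1 and [19].

A class excluding a planar minor has bounded treewidth [18], and graphs in any proper minor-closed class have treewidth $O(\sqrt n)$ [2]. So (b) follows from Proposition 4 and Theorem 2.

Finally, take $G$ from Theorem 2 and add one vertex adjacent to all others. The result is $K_6$-minor-free. Let $T$ be $V(G)$, together with the new vertex if needed to make $|T|$ even. The equations $x(\delta(v))=1$, for $v\in V(G)$, define a face of the $T$-join polytope, and this face projects onto $\mathrm{MP}(G)$. ∎
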